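\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{a4wide,amsmath,amssymb,amsthm,hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{assumption}{Assumption}
\numberwithin{equation}{section}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Ran}{Ran}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\vol}{vol}
\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\sN}{\mathsf N}
\newcommand{\sB}{\mathsf B}
\newcommand{\sA}{\mathsf A}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Spectral estimates under a lower curvature bound]{Spectral estimates for the Laplace--Beltrami operator under a lower curvature bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a complete manifold with Ricci curvature bounded below, a set from which the spectral projectors can be observed at cost $Ce^{C\Lambda}$ must be thick. The converse is known when the sectional curvature is bounded on both sides. We prove that, under the lower Ricci bound alone, the converse is true in dimension two and false in every higher dimension. On surfaces, and for bounded sectional curvature in any dimension, we obtain a constant of the same form as the optimal Euclidean one. In dimension at least eight, we construct a thick set from which no estimate holds at a fixed frequency, and from which the heat equation is not observable in any time.
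\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Assumption and main results}

Let $(M,g)$ be a smooth, complete, connected Riemannian manifold without boundary, of dimension $d\ge2$. We write $\Delta$ for its Laplace--Beltrami operator, $|E|$ for the volume of a set $E$, and $\Pi_\Lambda=\mathbf 1_{\sqrt{-\Delta}\le\Lambda}$. A Borel set $\omega\subset M$ satisfies the \emph{spectral estimate} if, for some $C>0$,
\begin{equation}\label{spec}
\|f\|_{L^2(M)}\le Ce^{C\Lambda}\|f\|_{L^2(\omega)}\qquad\text{for all }\Lambda\ge0,\ f\in\Ran\Pi_\Lambda .
\end{equation}
It is called \emph{thick} if it satisfies the following assumption.

\begin{assumption}\label{thick}
There exist $R>0$ and $\delta\in(0,1]$ such that $|\omega\cap B(x,R)|\ge\delta|B(x,R)|$ for every $x\in M$.
\end{assumption}

Thickness is necessary for \eqref{spec} whenever the Ricci curvature is bounded below \cite{DR}. We determine the dimensions in which this curvature bound also makes it sufficient.

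\begin{theorem}\label{thm1}
Let $\kappa\ge0$ and suppose that either
\begin{enumerate}
\item[(a)] $d=2$ and the Gauss curvature is at least $-\kappa$, or
\item[(b)] $d\ge2$ and the sectional curvatures lie in $[-\kappa,\kappa]$.
\end{enumerate}
Then a Borel set $\omega$ satisfies \eqref{spec} if and only if it is thick. More precisely, under Assumption \ref{thick},
\begin{equation}\label{main}
\|f\|_{L^2(M)}\le\Big(\frac2\delta\Big)^{C(1+R\Lambda)}\|f\|_{L^2(\omega)}\qquad\text{for all }\Lambda\ge0,\ f\in\Ran\Pi_\Lambda,
\end{equation}
where $C$ depends only on $d$ and $\kappa R^2$.
\end{theorem}

In case (a) there is no upper bound on the curvature and no lower bound on the injectivity radius or on the volume of balls. The analogue of (a) fails from dimension three on.

\begin{theorem}\label{thm2}
For every $d\ge3$ there are a complete $d$-manifold with Ricci curvature bounded below, a thick set $\omega$, a constant $c>0$, numbers $\Lambda_j\to\infty$ and nonzero functions $f_j\in\Ran\Pi_{\Lambda_j}$ such that
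\[\|f_j\|_{L^2(\omega)}\le \exp\big(-c\Lambda_j\sqrt{\log\Lambda_j}\big)\|f_j\|_{L^2(M)}.\]
\end{theorem}

One could still hope for an estimate with a worse dependence on $\Lambda$. In high dimension there is none.

\begin{theorem}\label{thm3}
For every $d\ge8$ there are a complete $d$-manifold with Ricci curvature bounded below, a thick set $\omega$ and $\Lambda>0$ such that
\[\inf\big\{\|f\|_{L^2(\omega)}:\ f\in\Ran\Pi_\Lambda,\ \|f\|_{L^2(M)}=1\big\}=0.\]
Moreover, there are no $T,C>0$ such that $\|e^{T\Delta}u\|^2_{L^2(M)}\le C\int_0^T\|e^{t\Delta}u\|^2_{L^2(\omega)}dt$ for all $u\in L^2(M)$.
\end{theorem}

We do not settle whether \eqref{spec} follows from thickness under a lower bound on the \emph{sectional} curvature when $d\ge3$, nor whether Theorem \ref{thm3} holds for $3\le d\le7$.

\subsection{Some bibliography on spectral estimates}

On $\R^d$, the equivalence between thickness and \eqref{spec} is the Logvinenko--Sereda theorem. Kovrijkine \cite{Ko} proved it with a constant of the form \eqref{main}, which is optimal there up to the value of $C$. Thickness also characterizes observability of the Euclidean heat equation \cite{EV,WWZZ}. For variable coefficients, Burq and Moyano \cite{BM} combined the harmonic extension of Jerison and Lebeau \cite{JL} with the propagation of smallness of Logunov and Malinnikova \cite{LM}.

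Rouveyrol \cite{Ro} proved the equivalence on the hyperbolic half-plane. Deleporte and Rouveyrol \cite{DR} extended it to surfaces with hyperbolic ends, proved the necessary condition quoted above, and raised the question of how the constant depends on $(R,\delta)$. The closest work to ours is that of Deleporte, Lagac\'e and Rouveyrol \cite{DLR}. They prove \eqref{spec} in case (b), with a constant that depends on $d,\kappa,R,\delta$ in an unspecified way. Thus only the form \eqref{main} is new in case (b). They ask for the largest class of manifolds on which the equivalence holds, and point out that a lower Ricci bound does not provide the Lipschitz charts required by \cite{LM}. Under such a bound, Rose and Tautenhahn \cite{RT} obtained estimates below a frequency threshold. Theorem \ref{thm3} shows that some threshold is unavoidable.

Theorem \ref{thm3} is also related to unique continuation on singular spaces. Deng and Zhao \cite{DZ} proved weak unique continuation for harmonic functions on $\mathrm{RCD}(K,2)$ spaces, and disproved the strong property on $\mathrm{RCD}(K,N)$ spaces for $N\ge4$. Our construction yields a Ricci limit space on which the weak property fails for eigenfunctions; see the remark in Subsection \ref{s:thm3}.

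\subsection{Scheme of the proofs}

Section \ref{s:pos} contains the proof of Theorem \ref{thm1}. Its main step is a three-cylinder inequality for the harmonic extension of $f$, which we derive on surfaces from a Carleman estimate for the system $(\Delta^kf)_k$. That estimate is related to the two-dimensional estimates with subharmonic weights used, for instance, in \cite{DF}. Its weight is a function of the distance to a point, and the Hessian of the distance enters only through Bishop's inequality. We then pass to measurable sets by a stopping-time version of the halving of doubling indices in \cite{LM}, which needs no coordinates. The local estimates are summed as in \cite{Ko}.

The counterexamples are built in Section \ref{s:neg}. For Theorem \ref{thm2} we trap waves near the core of a solid torus. The metric is a logarithmic variant of the warped products of \cite{Na,PW}, and the trapping is the one known for Grushin operators \cite{BCG}. For Theorem \ref{thm3} we let Fourier modes of increasing frequency replace one another, as in the examples of Pli\'s, Miller and Filonov \cite{Pl,Mi,Fi}. Here each new mode overtakes the previous one by travelling along thin tubes of codimension three. The negative curvature of the tubes is compensated by a time change, as in \cite{CMT}, which we realize by warping with a small sphere, as in \cite{HNW}. The results that we quote are stated in Appendix \ref{app}.

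The letters $c,C$ denote positive constants that may change from line to line. The symbol $\Delta$ is the flat Laplacian when it acts on functions in Subsection \ref{s:blocks}.

\section{Proof of Theorem \ref{thm1}}\label{s:pos}

\subsection{Proof of the spectral estimate}

By (A1) in Appendix \ref{app}, we only have to prove \eqref{main}. We rescale so that $R=1$. In this section, constants depend only on $d$ and $\kappa$. We may assume that $f\in\Ran\Pi_\Lambda$ is real and nonzero. The function $U(\cdot,s)=\cosh(s\sqrt{-\Delta})f$ is harmonic on $M\times\R$, and we set
\[S(x,r)=\sup_{B(x,r)\times(-r,r)}|U|.\]
We shall use the following two inequalities, proved in Subsection \ref{s:three}.

\begin{lemma}\label{cauchy}
There are $c_1,\alpha\in(0,1)$ such that, for $y\in M$ and $r\le1$,
\[S(y,c_1r)\le C\Big(\frac1{|B(y,r)|}\int_{B(y,r)}f^2\Big)^{\alpha/2}S(y,r)^{1-\alpha}.\]
\end{lemma}

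\begin{lemma}\label{three}
There is $c_0\in(0,1/2)$ such that, for $y\in M$ and $r,\rho\in(0,1]$,
\[S(y,c_0r)\le C\,S(y,\rho r)^\theta S(y,r)^{1-\theta},\qquad\theta=\frac1{C\log(2/\rho)}.\]
\end{lemma}

In particular $S$ never vanishes, since $M$ is connected. Put $L=1+2/c_0$, and suppose that $Lr\le1$ and $N\ge1$. Applying Lemma \ref{three} at a point $y\in B(x,r)$, with outer radius $2r/c_0$, we find that
\begin{equation}\label{V}
S(x,Lr)\le\cM\le e^NS(x,r)\ \Longrightarrow\ S(y,\rho r)\ge(\rho/2)^{CN}\cM\quad\text{for }y\in B(x,r),\ \rho\le1 .
\end{equation}

We next introduce dyadic cubes in the sense of Christ \cite{Ch}. Let $\varrho_j=L^{-1}(2L)^{-j}$ and let $X_j$ be a maximal $\varrho_j/2$-separated set, for $j\ge0$. Choose for each point of $X_{j+1}$ a nearest point of $X_j$, called its parent. By a diagonal argument, every $y\in M$ is the limit of a line of descent. We enumerate each $X_j$ and assign to $y$ the lexicographically first such line. The cube $Q$ of generation $j$ with centre $x_Q\in X_j$ consists of the points whose line passes through $x_Q$. The cubes form nested Borel partitions of $M$. Since $2L\ge10$,
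\[B(x_Q,\varrho_j/8)\subset Q\subset B(x_Q,\varrho_j),\]
and the centre of a child of $Q$ is within $\varrho_j/2$ of $x_Q$. We write
\[S_Q=S(x_Q,\varrho_j),\qquad N(Q)=1+\log\frac{S(x_Q,L\varrho_j)}{S_Q}.\]
The proof of the next lemma is postponed to Subsection \ref{s:remez}.

\begin{lemma}\label{remez}
There is $b>0$ such that $\int_Q(S_Q/|f|)^{b/N}\le C|Q|$ for every cube $Q$ and every $N\ge N(Q)$.
\end{lemma}

If $E\subset Q$ and $|E|\ge\gamma|Q|$, Chebyshev's inequality then gives $|f|\ge(c\gamma)^{N(Q)/b}S_Q$ on half of $E$. Hence
\begin{equation}\label{local}
\int_Ef^2\ge(c\gamma)^{CN(Q)}|Q|S_Q^2 .
\end{equation}

Now let $Q$ range over the cubes of generation $0$, and put $\cM_Q=S(x_Q,4)$. The mean value inequality and volume doubling yield
\[\sum_Q|Q|\cM_Q^2\le C\int_{-5}^5\|U(\cdot,s)\|_{L^2(M)}^2ds\le\tfrac12e^{2N}\|f\|_{L^2(M)}^2,\qquad N=C(1+\Lambda).\]
Call $Q$ good if $S_Q\ge e^{-N}\cM_Q$. The other cubes carry at most half of $\|f\|_{L^2(M)}^2$.

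Let $Q$ be good. The ball $B(x_Q,1)$ meets a bounded number of cubes, all of volume comparable to $|Q|$. One of them, $Q^*$, therefore satisfies $|\omega\cap Q^*|\ge c\delta|Q^*|$. We apply \eqref{V} a bounded number of times along a geodesic from $x_Q$ to $x_{Q^*}$, with $r=\varrho_0$, $\rho=1$ and $\cM=\cM_Q$. This gives $S_{Q^*}\ge e^{-CN}\cM_Q$, and so $N(Q^*)\le CN$. By \eqref{local},
\[\int_{\omega\cap Q^*}f^2\ge(c\delta)^{CN}|Q|\cM_Q^2\ge(c\delta)^{CN}\int_Qf^2 .\]
Each $Q^*$ comes from a bounded number of cubes $Q$. Summing over the good cubes proves \eqref{main}.

\subsection{Proof of Lemma \ref{remez}}\label{s:remez}

Let $N\ge N(Q)$. Pick a point of $Q$ at random for the normalized volume, and let $Q=Q_0\supset Q_1\supset\cdots$ be the successive cubes containing it. We have $N(Q_i)\le1+\log(S_{Q_{i-1}}/S_{Q_i})$. Hence \eqref{V} gives a constant $C_1\ge1$ such that
\begin{equation}\label{linear}
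\log\frac{S_Q}{S_{Q_i}}\le C_1Ni,\qquad\sum_{l=1}^iN(Q_l)\le C_1Ni .
\end{equation}

We claim that there are constants $N_0\ge2$ and $m\in\mathbb N$ with the following property. Every cube $P$ with $N(P)\le2C_1N$ contains a cube $P'$, lying $m$ generations below it, such that
\begin{equation}\label{success}
N(P')\le N/2\ \text{ if }N>N_0,\qquad|f|\ge cS_{P'}\text{ on }P'\ \text{ if }N\le N_0 .
\end{equation}

To see this, let $x$ and $\varrho$ be the centre and radius of $P$, and let $\cM=S(x,L\varrho)$. By \eqref{V} and Lemma \ref{cauchy}, $\sup_{B(x,\varrho/32)}|f|\ge e^{-CN}\cM$. Let $\ell$ be an integer and $\sigma=\varrho/(32\ell)$. The maxima of $|f|$ on the closed balls of centre $x$ and radii $\varrho/32+i\sigma$, $0\le i\le\ell$, all lie in $[e^{-CN}\cM,\cM]$. Two consecutive ones thus have ratio at most $e^{CN/\ell}$. This provides $z\in P$ with
\[|f(z)|\ge e^{-CN}\cM,\qquad\mu:=\sup_{B(z,\sigma)}|f|\le e^{CN/\ell}|f(z)|.\]
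Applying Lemma \ref{cauchy} $\ell$ times at $z$, we get
\[S(z,c_1^\ell\sigma)\le C^{1/\alpha}\mu\,(\cM/\mu)^{(1-\alpha)^\ell}\le C^{1/\alpha}e^{N/4}|f(z)|,\]
once $\ell$ is fixed large enough. Let $P'$ be the cube containing $z$ that lies $m$ generations below $P$. For $m$ large, the last inequality gives $N(P')\le C+N/4$ with $C$ independent of $m$, and this determines $N_0$. If $N\le N_0$, then $|f(z)|\ge c\cM$, while $|\nabla f|\le C\cM/\varrho$ on $P$ by the gradient estimate. After increasing $m$, we have $|f|\ge c\cM/2$ on $P'$. This proves the claim.

Set $i_1=0$, and let $i_{k+1}$ be the first $i\ge i_k+m$ with $N(Q_i)\le2C_1N$. By \eqref{linear}, at least half of the indices in any interval $[1,i]$ satisfy this bound, so $i_k\le2mk$. Let $\nu$ be the first $k$ for which $Q_{i_k+m}=(Q_{i_k})'$. Volume doubling gives $|P'|\ge c|P|$, whence $\mathbb P(\nu>k)\le(1-c)^k$. The cubes $\widehat Q=Q_{i_\nu+m}$ partition $Q$ up to a null set, and $\log(S_Q/S_{\widehat Q})\le3mC_1N\nu$. For a small constant $b$ we therefore have
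\[\mathbb E\big[(S_Q/S_{\widehat Q})^{b/N}\big]\le C_2 .\]

Let $\Theta(N)$ be the supremum of $|Q|^{-1}\int_Q(S_Q/|f|)^{b/N}$ over the cubes with $N(Q)\le N$. If $N\le N_0$, then \eqref{success} gives $\Theta(N)\le C_3$. If $N>N_0$, then \eqref{success} and the Cauchy--Schwarz inequality on each $\widehat Q$ give $\Theta(N)\le C_2\Theta(N/2)^{1/2}$. By induction, $\Theta\le\max(C_3,C_2^2)$. \qed

\subsection{Proof of Lemmas \ref{cauchy} and \ref{three}}\label{s:three}

All the functions $\partial_s^jU$ are harmonic. Iterating the gradient estimate, we obtain, for $r\le1$,
\begin{equation}\label{deriv}
|\partial_s^jU(\cdot,0)|+r|\nabla\partial_s^jU(\cdot,0)|\le C^{j+1}j!\,r^{-j}S(y,r)\quad\text{on }B(y,r/2).
\end{equation}
Note that $\partial_s^{2k}U(\cdot,0)=(-\Delta)^kf$.

\begin{proof}[Proof of Lemma \ref{cauchy}]
The map $s\mapsto U(\cdot,s)$ is entire with values in $L^2(B(y,r/2))$. By \eqref{deriv}, its norm is at most $C|B(y,r)|^{1/2}S(y,r)$ for $|s|\le cr$. On the imaginary diameter of this disc we have $U(\cdot,i\sigma)=\cos(\sigma\sqrt{-\Delta})f$, so the norm is at most $\|f\|_{L^2(B(y,r))}$ by finite speed of propagation. The two-constants theorem in each half-disc interpolates these bounds for $|s|\le cr/2$. The mean value inequality on $M\times\R$ completes the proof.
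\end{proof}

Case (a) of Lemma \ref{three} rests on the following Carleman estimate, proved in Subsection \ref{s:carleman}.

\begin{proposition}\label{carleman}
Assume (a). There are $\eps,r_0\in(0,1/4)$ and $C>0$ with the following property. Let $y\in M$, let $a\ge3$ be an integer, and set $r=\operatorname{dist}(y,\cdot)$, $dm=r^{-2}d\vol$,
\[t_n=\eps n^2\Big(\frac{a+1-n}a\Big)^{1/2},\qquad e^{\phi_n}=\frac{(e^r/r)^n}{t_{n+1}\cdots t_a}.\]
Then, for all real $u_2,\dots,u_a\in C_c^\infty(\{0<r<r_0\})$, with $u_1=0$,
\[\sum_{n=2}^an^3\int r\,e^{2\phi_n}u_n^2\,dm\le C\sum_{n=2}^a\int r^4e^{2\phi_n}(\Delta u_n-u_{n-1})^2\,dm.\]
\end{proposition}

\begin{proof}[Proof of Lemma \ref{three}]
Dilating the metric preserves (a) and (b), so we may take the outer radius equal to $1$. We normalize $S(y,1)=1$ and put $\eta=S(y,\rho)$.

In case (b), lift $U$ by $\exp_y$. For small $r$, $S(y,r)$ is the supremum of the lift on $B(0,r)\times(-r,r)\subset T_yM\times\R$. In the coordinates of (A3) these cylinders are comparable to Euclidean balls, and the lemma follows from (A4).

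Assume (a). Let $r_1\le r_0/4$ be a constant to be chosen. We shall take $c_0=c_1r_1$, so we may suppose that $\rho\le r_1$. By (A2) there is a smooth cutoff $\chi$ equal to $1$ on $\{\rho/2\le r\le r_0/4\}$ and supported in $\{\rho/4\le r\le r_0/2\}$, for which $|\nabla\chi|^2+|\Delta\chi|$ is at most $C\rho^{-2}$ on the inner annulus and at most $C$ on the outer one. We apply Proposition \ref{carleman} to $u_n=\chi\Delta^kf$, where $k=a-n$. Since $a!/n!\ge k!$ and $a^k/k!\le e^a$,
\[t_{n+1}\cdots t_a=\eps^k(a!/n!)^2(k!/a^k)^{1/2}\ge C^{-a}(2k)!.\]
We claim that
\begin{equation}\label{errors}
re^{\phi_n}|\Delta u_n-u_{n-1}|\le C^a(1+\rho^{-2a}\eta).
\end{equation}
For $n\ge3$ we have $\Delta u_n-u_{n-1}=[\Delta,\chi]\Delta^kf$. Then \eqref{errors} follows from \eqref{deriv}, used with radius $1$ on the outer annulus and with radius $\rho$ on the inner one. For $n=2$ there is the additional term $\chi\Delta^{a-1}f$. Bounding the value of $\Delta^{a-1}f$ at $y$ and its gradient by \eqref{deriv}, we get
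\[|\Delta^{a-1}f|\le C^a(2a-2)!\,(\rho^{2-2a}\eta+r).\]
Since $re^{\phi_2}\le C^ar^{-1}/(2a-2)!$ and $r\ge\rho/4$ on the support of $\chi$, \eqref{errors} holds again.

Keeping only the term $n=a$ on the left of the Carleman estimate, we find
\[\int_{\rho/2\le r<r_1}f^2\le(Cr_1)^{2a}(1+\rho^{-2a}\eta)^2|B(y,1)|,\]
with $C$ independent of $r_1$. Choose $r_1$ so that $Cr_1\le1/e$. As $|f|\le\eta$ on $B(y,\rho/2)$, volume doubling gives
\[\Big(\frac1{|B(y,r_1)|}\int_{B(y,r_1)}f^2\Big)^{1/2}\le C(e^{-a}+\rho^{-2a}\eta).\]
This is also true for $a=0,1,2$, because $|f|\le1$. Take the largest integer $a$ with $\eta\le(\rho^2/e)^a$, or let $a\to\infty$ if $\eta=0$. The right-hand side is then at most $C\eta^{1/(1+2\log(1/\rho))}$, and Lemma \ref{cauchy} concludes the proof.
\end{proof}

\subsection{Proof of Proposition \ref{carleman}}\label{s:carleman}

In this proof, constants do not depend on $a$, $\eps$ or $r_0$. All integrals are taken against $dm$, and $\|\cdot\|$ is the norm of $L^2(dm)$. Off the cut locus of $y$, which is a null set, we write $\partial$ or a dot for the covariant derivative $r\nabla_{\partial_r}$. The Gauss curvature is denoted by $K$.

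\medskip\noindent\emph{Integration along rays.}
In polar coordinates, $dm=j\,\frac{dr}r\,d\vartheta$ up to the cut point of each ray, and Bishop's inequality reads $\dot j/j\le\kappa r^2/3$. Let $q\ge0$ be smooth along each ray up to its cut point, and supported in a compact subset of $\{0<r<r_0\}$. Integrating by parts along rays, and dropping the nonnegative term at the cut points, we get
\begin{equation}\label{ray}
\int\dot q\ge-C\int r^2q .
\end{equation}

\medskip\noindent\emph{Three identities.}
Regard $u=(u_n)$ as a vector. Let $\sN=\operatorname{diag}(n)$, $\phi=\operatorname{diag}(\phi_n)$ and $\tau=-\dot\phi=(1-r)\sN$. Put
\[v=e^\phi u,\qquad w=re^\phi\nabla u,\qquad p=w\cdot\nabla r=\dot v+\tau v,\qquad G=r^2e^\phi\Delta u .\]
Define a matrix $T$ by $(Tv)_n=re^rt_nv_{n-1}$ for $n\ge3$ and $(Tv)_2=0$. Then $h=G-Tv$ has components $r^2e^{\phi_n}(\Delta u_n-u_{n-1})$, and we must prove that $\int r|\sN^{3/2}v|^2\le C\|h\|^2$.

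For any matrix $A(r)$ and any skew-symmetric matrix $\sB(r)$, we have
\begin{gather}
\int|\dot w|^2+\ip{(\tau-1)w}{\dot w}+\tfrac12Kr^2|w|^2=\int\ip G{\dot p},\label{I1}\\
\int\ip{\sB(\dot w+\tau w)}w=\int\ip{\sB G}p,\label{I2}\\
\int\ip{AG}v+\ip{Aw}w+\ip{(\dot A-\tau A-A\tau)p}v=0.\label{I3}
\end{gather}
Identity \eqref{I3} is Green's formula with the Lipschitz weight $e^\phi Ae^\phi$. The other two come from Bochner's formula
\[\Div(\Delta u_k\nabla u_l-\nabla^2u_k\nabla u_l)=\Delta u_k\Delta u_l-\nabla^2u_k:\nabla^2u_l-K\nabla u_k\cdot\nabla u_l\]
and from the relation $r^2e^\phi\nabla_{\partial_r}\nabla u=\dot w+(\tau-1)w$. For \eqref{I1}, take $k=l=n$, integrate against $r^2e^{2\phi_n}d\vol$, and use the two-dimensional identity
\[(\Delta u_n)^2-|\nabla^2u_n|^2=2\big(\partial_r^2u_n\,\Delta u_n-|\nabla_{\partial_r}\nabla u_n|^2\big).\]
For \eqref{I2}, integrate against a skew-symmetric matrix $\Sigma_{lk}(r)$ with $\Sigma'=re^\phi\sB e^\phi$. The right-hand side of Bochner's formula is symmetric in $(k,l)$, so it drops out. These integrations by parts use only first derivatives of $r$.

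\medskip\noindent\emph{Negligible terms.}
Let $T_\pm=(T\pm T^*)/2$. From now on, $\sB$ is the skew-symmetric solution of $\tau\sB+\sB\tau=T_-$. Its entries below the diagonal are $re^rt_n/(2(1-r)(2n-1))$. We denote by $O_k$ any matrix of bounded bandwidth whose entries in row $n$ are at most $C\eps rn^k$ in modulus. Then
\begin{equation}\label{symbols}
\sB,\ \dot\sB,\ [\tau,\sB]=O_1,\qquad T,\ \dot T,\ [\tau,T],\ [\sB,T],\ [\sB,T^*]=O_2,\qquad T_-=2\tau\sB+O_1 .
\end{equation}
Only $[\sB,T]$ and its transpose $[\sB,T^*]$ need comment. Up to a factor $O(r^2)$, their entries are $t_nt_{n-1}(\frac1{2n-1}-\frac1{2n-3})$ and differences of consecutive values of $t_n^2/(2n-1)$, where $t_2$ and $t_{a+1}$ are read as $0$. Both are $O(\eps^2n^2)$.

Put $D=\partial-\sB$, so that $\partial\ip XY=\ip{DX}Y+\ip X{DY}$. Let
\[E=Dv,\qquad F=DE+\tau E,\qquad\mathcal J=\int r|\sN^{1/2}w|^2+|\sN E|^2 .\]
From $p=E+(\tau+\sB)v$ we deduce, for small $\eps$,
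\begin{gather}
|\sN^{3/2}v|\le C\big(|\sN^{1/2}w|+|\sN^{1/2}E|\big),\label{vbound}\\
Dp=F+\sB E+(-r\sN+O_1)v.\label{Dp}
\end{gather}
By \eqref{vbound}, it suffices to prove that $\mathcal J\le C\|h\|^2$. We write $X\approx Y$ when $|\int(X-Y)|\le C\eps\mathcal J+C\mathcal J^{1/2}\|h\|$. By \eqref{vbound}, each of the following terms is $\approx0$:
\[\ip{O_1w}w,\quad\ip{O_2p}v,\quad\ip{O_2E}v,\quad\ip{O_2E}E,\quad\ip{O_3v}v,\quad\ip G{O_1v},\quad\ip G{r\sN v}.\]

\medskip\noindent\emph{Upper bound.}
Consider
\[\mathcal L=|Dw|^2+\ip{(\tau-1)w}{\dot w}+\tfrac12Kr^2|w|^2,\]
and note that $|Dw|^2=|\dot w|^2+2\ip{\sB\dot w}w-\ip{\sB^2w}w$. Identity \eqref{I2}, and identity \eqref{I3} with $A=\sB^2$ and with $A=T_-/2$, give respectively
\begin{gather*}
\ip{\sB\dot w}w\approx-\ip G{\sB p},\qquad-\ip{\sB^2w}w\approx\ip G{\sB^2v}-2\ip{\tau\sB^2p}v,\\
-\ip G{\sB\tau v}\approx2\ip{\tau^2\sB p}v .
\end{gather*}
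Moreover $\dot p-2\sB p+\sB^2v=Dp-\sB E-\sB\tau v$. Combining these relations with \eqref{I1} and \eqref{Dp}, we obtain
\[\mathcal L\approx\ip GF+2\ip{(\tau^2\sB-\tau\sB^2)p}v .\]
The matrix $(\tau^2\sB-\tau\sB^2)(\tau+\sB)$ equals $\tau^3\sB-\tau\sB^3+O_3$, whose symmetric part is $O_3$. So $p$ may be replaced by $E$ in the last term. Next, by \eqref{symbols},
\[\ip{Tv}{DE}\approx\partial\ip{Tv}E,\qquad\ip{Tv}{\tau E}\approx\ip{(T_+\tau-2\tau^2\sB)E}v .\]
The two terms containing $\tau^2\sB$ cancel. Let $P$ be the symmetric part of $T_+\tau-2\tau\sB^2$. It differs from this matrix by $O_2$, and both $P$ and $[D,P]$ are $O_3$. Hence $\ip{PE}v\approx\frac12\partial\ip{Pv}v$, and
\begin{equation}\label{upper}
\mathcal L\approx\ip hF+\dot q_1,\qquad q_1=\ip{Tv}E+\tfrac12\ip{Pv}v .
\end{equation}

\medskip\noindent\emph{Lower bound.}
We have
\[\ip{(\tau-1)w}{\dot w}=\tfrac12\partial\ip{(\tau-1)w}w+\tfrac r2|\sN^{1/2}w|^2.\]
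As $\nabla r$ is parallel along rays, \eqref{Dp} gives
\[|Dw|^2\ge|Dp|^2\ge\tfrac12|F|^2-Cr^2\big(|\sN E|^2+|\sN v|^2\big).\]
For small $r_0$, we also have
\[|F|^2=|DE|^2+|\tau E|^2+\partial\ip{\tau E}E-\ip{[D,\tau]E}E\ge\tfrac12|\sN E|^2+\partial\ip{\tau E}E .\]
Since $K\ge-\kappa$, it follows that
\begin{equation}\label{lower}
\int\mathcal L\ge\tfrac14\|F\|^2+\big(\tfrac18-Cr_0\big)\mathcal J+\int\dot q_0,\qquad q_0=\tfrac12\ip{(\tau-1)w}w+\tfrac14\ip{\tau E}E .
\end{equation}

Because $n\ge2$ and $r\le1/4$, we have $\tau-1\ge\sN/4$. Thus $q_0$ is comparable to $|\sN^{1/2}w|^2+|\sN^{1/2}E|^2$, and $|q_1|\le C\eps q_0$ by \eqref{vbound}. For small $\eps$, inequality \eqref{ray} applies to $q=q_0-q_1$ and gives $\int\dot q\ge-Cr_0\mathcal J$. Comparing \eqref{upper} with \eqref{lower}, we arrive at
\[\tfrac14\|F\|^2+\big(\tfrac18-Cr_0-C\eps\big)\mathcal J\le\|h\|\,\|F\|+C\mathcal J^{1/2}\|h\|.\]
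Fixing $\eps$ and $r_0$ small yields $\mathcal J\le C\|h\|^2$. This proves Proposition \ref{carleman}, and with it Theorem \ref{thm1}. \qed

\section{Proof of Theorems \ref{thm2} and \ref{thm3}}\label{s:neg}

Let $\T=\R/2\pi\mathbb Z$. Taking products with flat tori, we only need to treat $d=3$ and $d=8$. In both examples there is an $R$ such that every ball of radius $R$ contains a unit ball included in $\omega$. By volume doubling, $\omega$ is then thick.

\subsection{Proof of Theorem \ref{thm2}}

Let $\Sigma$ be a complete hyperbolic surface with infinitely many cusps, for instance $\mathbb C\setminus\mathbb Z$. The cusps have disjoint neighbourhoods bounded by horocycles of length $1$. Choose small numbers $\eta_j\to0$, and put
\[\ell(r)=-\tfrac12\log(r^2+\eta_j^2),\qquad\eps_j=\ell(0)^{-1/2}.\]
Over the $j$-th cusp, the product metric of $\Sigma\times\T$ reads
\[dr^2+\eps_j^2F(r)^2d\varphi^2+H(r)^2d\theta^2,\qquad F=e^r,\quad H=1,\qquad r<\log\frac1{2\pi\eps_j}.\]
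We take $\eta_j$ so small that the last bound exceeds $5$. We replace the part $\{r\le1\}$ by a solid torus $\{0\le r\le1\}$ with a metric of the same form, where
\[F=r\ell^{1/2},\qquad H=\ell^{1/2}\qquad\text{for }r\le1/4 .\]
On $[1/4,1/2]$ we interpolate $\log F$ and $\log H$ with their previous values by means of a fixed cutoff. By the choice of $\eps_j$, the metric is smooth at $r=0$. We obtain a complete manifold $M$, and we let $\omega$ be the complement of the solid tori.

Outside the cores $\{r\le1/4\}$, the curvature and the function $H$ are bounded uniformly in $j$. In a core, the eigenvalues of the Ricci tensor are
\[-\frac{F''}F-\frac{H''}H,\qquad-\frac{F''}F-\frac{F'H'}{FH},\qquad-\frac{H''}H-\frac{F'H'}{FH}.\]
With $x=r^2/(r^2+\eta_j^2)\in[0,1)$, they are equal to $(2(r^2+\eta_j^2)\ell)^{-1}$ times
\[4-4x+x/\ell,\qquad4-2x,\qquad2-2x .\]
So the Ricci curvature of $M$ is bounded below.

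Let $k=\lceil\eta_j^{-2}\rceil$. The functions $u$ with $\partial_\theta u=iku$ form a subspace that reduces $\Delta$. It contains the function $(1-r/\eta_j)_+e^{ik\theta}$, supported in the $j$-th core, whose Rayleigh quotient is at most $C\eta_j^{-2}+k^2/\ell(\eta_j)$. Hence it meets $\Ran\Pi_\Lambda$ in a nonzero space $V$, for $\Lambda^2=Ck^2/\log k$.

Let $\psi$ be a bounded Lipschitz function, independent of $\theta$, equal to $0$ on all the cores and to $ck$ on $\omega$, with $|\nabla\psi|\le2ck$. If $c$ is small, every $u\in V$ satisfies the Agmon inequality
\[\operatorname{Re}\ip{-\Delta u}{e^{2\psi}u}\ge\int\Big(\frac{k^2}{H^2}-|\nabla\psi|^2\Big)|e^\psi u|^2\ge c'k^2\big(\|e^\psi u\|^2-\|u\|^2\big).\]
Let $X$ be the norm of the map $u\mapsto e^\psi u$ from $V$ to $L^2(M)$. Since $\Delta$ maps $V$ to itself with norm at most $\Lambda^2$, we get $c'k^2(X^2-1)\le\Lambda^2X^2$. Thus $X\le2$ for large $j$, and $\|u\|_{L^2(\omega)}\le2e^{-ck}\|u\|_{L^2(M)}$ on $V$. As $k\ge c\Lambda\sqrt{\log\Lambda}$, the theorem follows. \qed

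\subsection{Proof of Theorem \ref{thm3}}\label{s:thm3}

Let $X=\R_t\times\T^3_x\times\T^2_\theta$. Given a function $W>0$ and a positive definite matrix field $\sA$ on $X$, and a constant $\varsigma>0$, we equip $X\times\mathbb S^2$ with the metric
\begin{equation}\label{metric}
g_X+\rho^2g_{\mathbb S^2},\qquad g_X=W\sA^{-1},\qquad\rho=\varsigma W^{-1}(\det\sA)^{1/4}.
\end{equation}
Its volume density is $\varsigma^2W$, and its Laplacian acts on functions on $X$ as $W^{-1}\Div(\sA\nabla\,\cdot)$. Its Ricci tensor has no mixed terms. On the spheres it equals $\rho^{-2}(1-\rho\Delta_{g_X}\rho-|\nabla\rho|_{g_X}^2)$ times the metric. On $X$ it equals
\[\mathcal R=\Ric_{g_X}-2\rho^{-1}\nabla^2_{g_X}\rho,\]
which does not depend on $\varsigma$. The next lemma is proved in Subsection \ref{s:blocks}.

\begin{lemma}\label{blocks}
There are constants $\lambda,C>0$ and $t_\infty>1$, and smooth $W_J,\sA_J,u_J$ on $X$ for $J\ge1$, such that:
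\begin{enumerate}
\item $\Div(\sA_J\nabla u_J)+\lambda W_Ju_J=0$;
\item $W_J$ and $\sA_J$ lie between $C^{-1}$ and $C$, they are equal to $1$ and $I$ for $|t|\ge t_\infty$, and $\mathcal R\ge-Cg_X$;
\item the restriction of $u_J$ to $\{|t|\le1\}$ is nonzero and independent of $J$, while $u_J\to0$ in $C^1(\{|t|\ge t_\infty\})$.
\end{enumerate}
\end{lemma}

We call $J$-th block the region $\{|t|\le t_\infty+1\}$ with the metric \eqref{metric} given by $W_J,\sA_J$. We choose $\varsigma=\varsigma_J\le1$ so small that the Ricci curvature is nonnegative in the directions of the spheres. We place the blocks in a row and join them by necks of length at least $4$ with metric
\[dt^2+dx^2+d\theta^2+\varsigma(t)^2g_{\mathbb S^2},\]
where $\varsigma\le1$ and the first two derivatives of $\log\varsigma$ are bounded by $1$. A half-infinite neck is attached before the first block. The resulting manifold $M$ is complete, and its Ricci curvature is bounded below. Let $\omega$ be the complement of the regions $\{|t|\le t_\infty\}$ of the blocks.

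Cut off $u_J$ in the part $\{t_\infty\le|t|\le t_\infty+1\}$ of the $J$-th block and normalize it. The factor $\varsigma_J^2$ in the volume cancels, and we obtain $\tilde u_J\in C_c^\infty(M)$ with
\[\|\tilde u_J\|_{L^2(M)}=1,\qquad\|(\Delta+\lambda)\tilde u_J\|_{L^2(M)}+\|\tilde u_J\|_{L^2(\omega)}\to0 .\]
By the spectral theorem, $\Pi_\Lambda\tilde u_J-\tilde u_J\to0$ in $L^2(M)$ whenever $\Lambda^2>\lambda$. Likewise $e^{t\Delta}\tilde u_J-e^{-t\lambda}\tilde u_J\to0$, uniformly for bounded $t\ge0$. Both assertions of Theorem \ref{thm3} follow. \qed

\medskip\noindent{\bf Remark.}
Identifying the two ends of each block gives closed $8$-manifolds of bounded diameter, with a common lower Ricci bound, which carry the quasimodes $\tilde u_J$. By (A5), a subsequence of these quasimodes converges to a nonzero eigenfunction on a limit space. This eigenfunction vanishes on the ball obtained as the limit of balls of radius $1/2$ centred in $\{|t|=t_\infty+1\}$. So weak unique continuation for eigenfunctions fails on Ricci limit spaces.

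\subsection{Proof of Lemma \ref{blocks}}\label{s:blocks}

\noindent\emph{The tubes.}
Let $\ell$ be small, and choose $b\in[\ell^2/2,\ell^2]$ with $2\pi/b\in\mathbb N$. Fix cutoffs $\sigma,\chi$ with values in $[0,1]$. The first is supported in $(\frac1{10},\frac9{10})$ and equals $1$ on $[\frac14,\frac34]$. The second is supported in $\{|x|<\frac12\}\subset\R^3$ and equals $1$ on $\{|x|\le\frac14\}$. Let
\[Z(t,x)=\sigma(t/\ell)^4\chi(x/b)\Phi(x),\qquad\Phi(x)=(1+|x|^2/b^{10})^{-1/4},\]
extended $b\mathbb Z^3$-periodically in $x$. Then $0\le Z\le1$ and $|\nabla^iZ|\le C_ib^{-5i}$. We have $Z\ge5/6$ when $\frac14\le t/\ell\le\frac34$ and $|x|\le b^5$. We claim that, with $C$ independent of $\ell$,
\begin{equation}\label{bump}
|\nabla^2Z|+|\nabla Z|^2\le C(C-\Delta Z).
\end{equation}
For $b/4\le|x|\le b/2$ we have $|\nabla^i\Phi|\le Cb^{2-i}$ for $i\le2$, so $Z$ is bounded in $C^2$ there. For $|x|\le b/4$, put $Y=\sigma^4\Phi/(b^{10}+|x|^2)$. A direct computation gives
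\[-\Delta_xZ\ge Y/4,\qquad|\nabla_x^2Z|+|\nabla_xZ|^2\le CY.\]
Since $b^{10}+|x|^2\le\ell^4$, we also have
\[|\partial_t^2Z|+|\partial_tZ|^2\le C\ell^{-2}\sigma^2\Phi\le C\sqrt Y,\qquad|\nabla_x\partial_tZ|\le C(Y+\sqrt Y).\]
Hence $-\Delta Z\ge Y/8-C$, and the left side of \eqref{bump} is at most $C(Y+1)$. This proves \eqref{bump}.

Suppose now that $W=e^{2\eps Z}$ and $\sA=I+\mathsf a(Z)$, where $\|\mathsf a\|_{C^2([0,1])}\le C\eps^2$. As $X$ has dimension $6$, the formula for a conformal change gives
\[\Ric_{g_X}=-4\eps\nabla^2Z-\eps(\Delta Z)I,\qquad-2\rho^{-1}\nabla^2_{g_X}\rho=4\eps\nabla^2Z,\]
both up to errors $O(\eps^2)(|\nabla^2Z|+|\nabla Z|^2)$. The Hessians cancel in the sum. By \eqref{bump}, for $\eps$ small,
\begin{equation}\label{ricci}
\mathcal R\ge-Cg_X\qquad\text{uniformly in }\ell .
\end{equation}
We fix such an $\eps$, with $\eps\le1/100$.

\medskip\noindent\emph{The amplitudes.}
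Let $k_0$ be a large integer, and set
\begin{gather*}
k_{j+1}=\lceil(1+\eps^3)k_j\rceil,\qquad\lambda=k_0^{3/2},\qquad m_j=(k_j^2-\lambda)^{1/2},\\
\ell_j=k_j^{-1/20},\qquad\Gamma_j=m_j\ell_j,\qquad t_0=1,\qquad t_{j+1}=t_j+\ell_j .
\end{gather*}
Then $t_\infty=\lim t_j$ is finite, and $1\le m_{j+1}/m_j\le1+2\eps^3$. Below, $o(1)$ refers to $k_0\to\infty$, uniformly in $j$. Let $b_j$ and $Z_j$ be the period and the function constructed above for $\ell=\ell_j$, with $Z_j$ translated to $[t_j,t_{j+1}]$. Note that $b_j$ is comparable to $k_j^{-1/10}$.

Let $A_0=e^{-m_0\langle t\rangle}$, where $\langle t\rangle$ is a fixed smooth even function equal to $|t|$ for $|t|\ge1/2$. Given $A_j$, put $\alpha_j=\log\max_xA_j(t_j,x)$. Let $A_{j+1}(t,x)$ be the bounded solution of
\[\Delta A_{j+1}=m_{j+1}^2(1-\eps^2Z_j)A_{j+1}\quad\text{for }t>t_j,\qquad A_{j+1}|_{t=t_j}=e^{\alpha_j-\eps^2\Gamma_j/10}.\]
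It is positive and $b_j\mathbb Z^3$-periodic. Harnack's inequality and interior estimates at scale $1/k_j$ give
\begin{equation}\label{harnack}
|\nabla^iA_{j+1}|\le C_ik_j^iA_{j+1}\qquad\text{for }t\ge t_j+1/k_j .
\end{equation}
By periodicity, the oscillation of $\log A_{j+1}$ on each of these slices is $O(k_jb_j)=o(\Gamma_j)$.

Write $s=(t-t_j)/\ell_j\in[0,1]$. For $t\ge t_j$ we have $\Delta A_j=m_j^2A_j$, so the maximum principle gives
\[\log A_j=\alpha_j-\Gamma_j(s+o(1)).\]
It also gives
\begin{equation}\label{Aup}
\log A_{j+1}\le\alpha_j-\Gamma_j\big(\eps^2/10+(1-\eps^2)s\big),
\end{equation}
and shows that $e^{m_{j+1}t}\min_xA_{j+1}(t,x)$ is nondecreasing in $t$.

The tubes improve this last bound. Let $t_-$ and $t_+$ correspond to $s=\frac14$ and $s=\frac34$. Let $\varphi$ be the first Dirichlet eigenfunction of the ball $\{|x|<b_j^5\}$, with $\varphi(0)=\max\varphi=1$. Define $\nu>0$ by
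\[\nu^2=m_{j+1}^2(1-\tfrac56\eps^2)+\pi^2b_j^{-10}.\]
For large $k_0$ we have $\nu\le m_{j+1}(1-\frac25\eps^2)$. The function $\varphi(x)\sinh(\nu(t_+-t))$ is a subsolution in the tube $(t_-,t_+)\times\{|x|<b_j^5\}$, and it vanishes on the boundary except at $t=t_-$. Comparing it with $A_{j+1}$ at the point $(t_+-1/k_j,0)$, and using \eqref{harnack}, we get
\[\min_xA_{j+1}(t_+,x)\ge e^{-\nu\ell_j/2-o(\Gamma_j)}\min_xA_{j+1}(t_-,x).\]
Consequently, for $s\ge3/4$,
\[\log A_{j+1}\ge\alpha_j-\Gamma_j\big(\eps^2/10+s-\eps^2/5+2\eps^3+o(1)\big).\]
Together with \eqref{Aup}, this shows that
\begin{equation}\label{swap}
\frac{A_{j+1}}{A_j}\le e^{-\eps^2\Gamma_j/30}\ \text{ for }s\le\frac1{20},\qquad\frac{A_j}{A_{j+1}}\le e^{-\eps^2\Gamma_j/30}\ \text{ for }s\ge\frac{19}{20}.
\end{equation}

\medskip\noindent\emph{The solution.}
Let $\theta_j$ denote the first coordinate of $\T^2$ when $j$ is even, and the second when $j$ is odd. For $|t|\le1$, set $u=A_0\cos(k_0\theta_0)$ and $W=1$. Let $\sA$ be the identity, except for its $\theta_0$-entry, which is $(\lambda+A_0''/A_0)/k_0^2$. This entry is positive for large $k_0$, and equals $1$ for $|t|\ge1/2$.

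For $t_j\le t\le t_{j+1}$, set $W=e^{2\eps Z_j}$ and
\[u=\chi_-(s)A_j\cos(k_j\theta_j)+\chi_+(s)A_{j+1}\cos(k_{j+1}\theta_{j+1}).\]
Here $\chi_+$ passes from $0$ to $1$ inside $(\frac1{40},\frac1{20})$, and $\chi_-$ passes from $1$ to $0$ inside $(\frac{19}{20},\frac{39}{40})$. Let $\sA$ be the identity, except for its $\theta_j$- and $\theta_{j+1}$-entries, which are
\[\frac{m_j^2+\lambda W}{k_j^2}\qquad\text{and}\qquad\frac{m_{j+1}^2(1-\eps^2Z_j)+\lambda W}{k_{j+1}^2}.\]
They equal $1$ where $Z_j=0$. As soon as $\lambda\le\eps k_0^2$, the bound \eqref{ricci} applies. The equation $\Div(\sA\nabla u)+\lambda Wu=0$ holds outside the two zones where $\chi_\pm$ vary.

In each of these zones we have $W=1$, $\sA=I$, and
\[u=A\cos\vartheta+\tilde A\cos\vartheta',\qquad(\Delta+\lambda)u=E\cos\vartheta'.\]
Here $A$ is the dominant amplitude, $\tilde A$ is the truncated one, $\vartheta,\vartheta'$ are the corresponding phases, and $E(t,x)$ comes from the derivatives of the cutoff. We add to $\sA$ the symmetric tensor $\beta$ whose only nonzero components, in the angular coordinates $(\vartheta,\vartheta')$, are
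\[\beta^{11}=\frac EA\cos\vartheta\cos\vartheta'-\frac{2E\tilde A}{A^2}\sin^2\vartheta',\qquad\beta^{12}=\beta^{21}=\frac{2E}A\sin\vartheta\sin\vartheta'.\]
Then
\[\beta\nabla u=-E\,(\sin\vartheta\cos\vartheta\cos\vartheta',\ 2\sin^2\vartheta\sin\vartheta'),\]
whose divergence is $-E\cos\vartheta'$. The equation now holds in these zones too. By \eqref{harnack} and \eqref{swap},
\[\|\beta\|_{C^2}\le Ck_j^Ce^{-\eps^2\Gamma_j/30}=o(1),\]
so $\mathcal R$ is uniformly bounded there. We now fix $k_0$ large enough for all the above to hold.

To define $W_J,\sA_J,u_J$, we stop the construction at $t_J$. For $t\ge t_J$ we set $W=1$, $\sA=I$ and $u=A_J\cos(k_J\theta_J)$, and we extend everything evenly in $t$. The metric on $\{|t|\le1\}$ is smooth and independent of $J$, so properties (1) and (2) hold. Finally, \eqref{Aup} gives $\alpha_{j+1}\le\alpha_j-\Gamma_j/2$, where $\Gamma_j$ is comparable to $k_j^{19/20}$. Therefore
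\[|u_J|+|\nabla u_J|\le Ck_Je^{\alpha_J}\to0\qquad\text{for }|t|\ge t_\infty,\]
which gives (3). \qed

\appendix

\section{Results quoted from the literature}\label{app}

\begin{enumerate}
\item[(A1)] On a complete manifold with Ricci curvature bounded below, every set satisfying \eqref{spec} is thick \cite[Theorem 2]{DR}.

\item[(A2)] On a complete manifold with a lower Ricci bound, the following hold for balls $B=B(x,r)$ with $r\le10$. The constants depend only on the dimension and on that bound.
\begin{itemize}
\item Volume doubling (Bishop--Gromov): $|B(x,2r)|\le C|B|$.
\item If $V$ is harmonic in $B$, then $|\nabla V(x)|\le Cr^{-1}\sup_B|V|$ \cite{CY} and $V(x)^2\le C|B|^{-1}\int_BV^2$ \cite{LS}.
\item There is $\chi\in C_c^\infty(B;[0,1])$, equal to $1$ on $B(x,r/2)$, with $|\nabla\chi|^2+|\Delta\chi|\le Cr^{-2}$ \cite[Theorem 6.33]{CC1}.
\end{itemize}
Moreover, $\cos(\sigma\sqrt{-\Delta})$ enlarges supports by at most $|\sigma|$ on any complete manifold \cite{CGT}.

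\item[(A3)] If the sectional curvatures lie in $[-\kappa,\kappa]$, the metric $\exp_y^*g$ has coordinates on a ball around $0\in T_yM$ in which it is uniformly elliptic and Lipschitz. The radius and the bounds depend only on $d$ and $\kappa$. See \cite{JK} and \cite[Section 2.3]{DLR}.

\item[(A4)] Let $\Div(A\nabla V)=0$ in the Euclidean unit ball, with $A$ symmetric, uniformly elliptic and Lipschitz. Then, for $\rho\le1$,
\[\sup_{B_{1/2}}|V|\le C\big(\sup_{B_\rho}|V|\big)^\theta\big(\sup_{B_1}|V|\big)^{1-\theta},\qquad\theta=\frac1{C\log(2/\rho)},\]
where $C$ depends only on the dimension and on the bounds for $A$. This is the three-ball form of the monotonicity of the frequency \cite{GL}.

\item[(A5)] A sequence of closed manifolds of fixed dimension and bounded diameter, with a common lower Ricci bound and normalized volume, has a subsequence converging in the measured Gromov--Hausdorff sense. The eigenvalues converge to those of the limit. Along a further subsequence, orthonormal eigenfunctions converge uniformly to orthonormal eigenfunctions of the limit \cite[Section 7]{CC2}. This is used only in the remark of Subsection \ref{s:thm3}.
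\end{enumerate}

\end{document}
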